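# A Ferrand–Obata theorem for Lorentzian manifolds without horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension n ≥ 3, the Einstein static universe is the only causal spacetime without observer horizons whose conformal group is essential. This was conjectured by García-Heveling and Zeghib. It follows from a properness theorem for smooth Lorentzian manifolds, which also proves the Lorentzian Lichnerowicz conjecture for two classes of closed manifolds. We show that the absence of horizons cannot be weakened to global hyperbolicity with a compact Cauchy surface, whatever the topology of that surface.

## 1. Introduction

Lorentzian manifolds (M,g) are smooth, connected and of dimension n ≥ 3. A group of conformal transformations is *essential* if it preserves no metric in the conformal class. A Lie group acting properly preserves a smooth volume density [Pa], so it is inessential. We write

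$$\mathbf E=(\mathbb R\times S^{n-1},\,-dt^2+d\sigma^2)$$

for the Einstein static universe.

### What was known

By the theorem of Ferrand and Obata [Fe, Ob], the conformal group of a Riemannian manifold acts properly unless the manifold is conformal to the round sphere or to Euclidean space. Plane waves show that there is no unrestricted Lorentzian analogue [Al]. Two conjectures take its place.

**The Lorentzian Lichnerowicz conjecture** [DG] says that a closed Lorentzian manifold with essential conformal group is conformally flat. Known cases include:

- analytic metrics on manifolds with finite fundamental group [MP];
- analytic metrics in dimension three, for the identity component of the group [FM];
- essential actions of noncompact semisimple groups [Pe].

A local version for conformal vector fields of closed analytic manifolds is proved in [DFMPZ].

**The conjecture of García-Heveling and Zeghib** [GZ2, Conjecture 1.3] concerns causal spacetimes with *no observer horizons*. This means that I⁺(γ) = I⁻(γ) = M for every inextendible causal curve γ. Such spacetimes are globally hyperbolic with compact Cauchy surfaces. The conjecture says that the group Conf↑(M) of time-orientation preserving conformal maps is essential if and only if M is conformal to **E**. Its authors proved that M is conformal to **E** when it is conformally flat, has finite fundamental group and has an essential *element* [GZ2]. They also proved that the group of time-orientation preserving *isometries* acts properly [GZ1].

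Globally hyperbolic spacetimes already known to be conformally flat are studied by Rossi Salvemini [Ro] and Smaï [Sm] through their maximal extensions. We use that theory in Theorem B(ii).

### Results

A *line* is an inextendible null geodesic. A *ray* is a null geodesic [0,b) → M that is inextendible at b. Fix one of the following two meanings for a null geodesic to be **tight**:

- (c) it contains no pair of conjugate points;
- (a) it is achronal. With this meaning we assume that M is a strongly causal spacetime.

Theorems A and B hold for either meaning.

**Theorem A.** *Suppose M has no tight ray. Then either Conf(M) acts properly on M, or the universal cover of M is conformal to **E**. In the second case, if M is globally hyperbolic, then M itself is conformal to **E**.*

**Corollary 1.** *The conjecture of García-Heveling and Zeghib holds in every dimension n ≥ 3. If a causal spacetime without observer horizons is not conformal to **E**, then Conf↑(M) = L ⋉ N, where N is compact and L is trivial, ℤ or ℝ.*

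**Corollary 2.** *Let M be closed.*

1. *If every line contains a pair of conjugate points, then Conf(M) is compact or M is conformally covered by **E**.*
2. *Suppose that M fibres over the circle with spacelike fibres, and that every point lies on a closed timelike curve. Then the identity component of Conf(M) is compact, or M is conformal to a cyclic quotient of **E**. If b₁(M) = 1, the same holds for the whole group.*

Part 1 applies, for example, to null complete metrics with Ric(v,v) > 0 on null vectors [HE, Proposition 4.4.5]. The hypotheses of part 2 are open in the C⁰ topology. So the Lichnerowicz conjecture holds for *all* smooth metrics C⁰-close to a product (S¹ × Σ, −dθ² + g_Σ) with Σ closed and b₁(Σ) = 0. This includes a C⁰-neighbourhood of the compact Einstein universe.

Excluding only tight lines is a much weaker hypothesis, and it allows noncompact Cauchy surfaces. It follows from null completeness together with the null convergence and null generic conditions [HE, Proposition 4.4.5].

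**Theorem B.** *Suppose M has no tight line and Conf(M) does not act properly.*

*(i) Some nonempty open subset of M is conformally flat.*

*(ii) Suppose also that M is globally hyperbolic, and either analytic or conformally flat. Then M is conformal to a causally convex open subset of **E** containing a Cauchy surface of **E**.*

**Corollary 3.** *Let M be a causal spacetime with I⁻(γ) = M for every future-inextendible causal curve γ. If Conf↑(M) does not act properly, then the Cauchy surfaces of M are spheres, and the future of one of them embeds conformally in **E**.*

Spatial compactness alone gives no such rigidity.

**Theorem C.** *Every closed connected manifold Σ of dimension at least 2 is a Cauchy surface of a smooth globally hyperbolic spacetime that has an essential conformal transformation and no nonempty conformally flat open subset.*

We do not settle the Lichnerowicz conjecture for general closed manifolds.

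The proofs use the classical projective parameter on null geodesics, which Markowitz [Ma] used to define a conformal pseudodistance. Frances [Fr] obtained curvature restrictions from sequences of conformal maps that degenerate with a uniform limit. We assume no equicontinuity. Instead, the projective parameter bounds from above the product of the stretching factors at two points of a null segment, while curvature bounds each factor from below. Together these bounds control the 2-jet of the map.

## 2. Preliminaries

Fix a complete Riemannian metric h on M. Lengths, norms and boundedness refer to h. For f ∈ Conf(M), write f\*g = Ω²g with Ω > 0.

The Lie group Conf(M) preserves the canonical parallelism of the conformal Cartan bundle, and so acts properly on that bundle [Ko, Chapters I and IV]. We use this in the following form.

**(P)** *Suppose p_k → p and f_k(p_k) → q. If df_k(p_k), its inverse and d log Ω_k(p_k) are bounded, then (f_k) has a convergent subsequence in Conf(M).*

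Call a sequence in Conf(M) *divergent* if it has no convergent subsequence. The action on M is nonproper exactly when there is

$$\text{a divergent sequence }(f_k)\text{ with }p_k\to p\text{ and }f_k(p_k)\to q. \tag{$*$}$$

### Tight segments

Both meanings of tightness have the following properties.

- **(T1)** Tightness is conformally invariant. A geodesic is tight if and only if all its compact subsegments are.
- **(T2)** Every point has a neighbourhood in which all null geodesic segments are tight.
- **(T3)** A ray or line that is not tight has a compact subsegment such that no C¹-close null geodesic segment is tight.

For the conformal invariance of null conjugate points, see [MS]. For (T2), take a convex normal neighbourhood in case (c), and a causally convex neighbourhood inside it in case (a).

In case (a), (T3) holds because the chronological relation is open. In case (c), take a segment starting at the first of two conjugate points and extending beyond the second. The index form on the positive definite bundle γ′^⊥/γ′ is then indefinite. This persists under perturbation and forces conjugate points [BEE, §10.3].

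We also need an elementary bound. The two Levi-Civita connections differ by a tensor. Hence along a g-geodesic η in a compact set, the derivative of log|η′| is bounded by a constant times |η′|. This gives:

**(G)** *Let K be compact and L > 0. Geodesics η with η(0) ∈ K, |η′(0)| = 1 and length at most L stay in a fixed compact set. Their speeds are uniformly bounded above and away from zero, and their affine lengths are uniformly bounded.*

In particular, rays have infinite length.

**Lemma 1.** *Let K ⊂ M be compact.*

*(i) If M has no tight ray, the tight segments starting in K have bounded length.*

*(ii) If M has no tight line, there is L such that, whenever a tight segment is cut at a point of K, one of the two pieces has length at most L.*

*Proof.* Suppose that γ_k: [0,b_k] → M are tight, start in K with unit speed, and have lengths tending to infinity. Pass to a subsequence whose initial vectors converge. Let γ: [0,b) → M be the ray with the limiting initial vector.

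For b′ < b, the maximal extensions of the γ_k converge to γ on [0,b′], with bounded lengths. So b_k > b′ for large k. By (T1) and (T3), γ is tight. This proves (i). Applying the same argument in both directions proves (ii). ∎

### Null coordinates

Any basis of T_pM consisting of null vectors extends to a local frame X₁,…,X_n of null fields with ∇_{X_i}X_i = 0. To obtain X_i, extend the vector to a null field along a transverse hypersurface and follow the geodesics. Let θ_i^s be the local flows, and put

$$\Phi_x(s_1,\dots,s_n)=\theta_n^{s_n}\circ\dots\circ\theta_1^{s_1}(x).$$

Fix a small relatively compact open neighbourhood U of p as in (T2). By the inverse function theorem there is an open neighbourhood U₁ of p such that the following hold for all small δ and all x ∈ U₁:

- Φ_x embeds [−δ,δ]ⁿ, with Jacobian uniformly bounded away from zero;
- all the flow segments involved lie in U.

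If x is close enough to p, the image of Φ_x contains a fixed neighbourhood of p.

### A curvature function on the null cone

Let W denote the Weyl tensor if n ≥ 4 and the Cotton tensor if n = 3. An open set is conformally flat exactly when W vanishes on it. For a null vector v, define w(v) ≥ 0 as follows.

- If n ≥ 4, w(v) is the norm of the endomorphism e ↦ W(e,v)v of the Euclidean space v^⊥/ℝv.
- If n = 3, w(v) = |W(v,e,v)|, where e ∈ v^⊥ and g(e,e) = 1. Here W is skew in its first two arguments.

The function w is continuous and homogeneous of degree 2. The (1,3) Weyl tensor and the (0,3) Cotton tensor are conformally invariant in the respective dimensions. Therefore

$$w(v)=\Omega^{\varepsilon}\,w(df\,v),\qquad \varepsilon=0\ \text{ if }n\ge4,\qquad \varepsilon=1\ \text{ if }n=3. \tag{1}$$

If W_p ≠ 0, then w does not vanish identically on the null cone at p.

- For n ≥ 4, the algebraic Weyl tensors with w ≡ 0 form a submodule of an irreducible O(1,n−1)-module. This submodule omits the nonzero Weyl tensors of plane waves, so it is zero.
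- For n = 3, w(v) is a nonzero constant times |Y(v,v)|, where Y is the symmetric trace-free Cotton–York tensor. If Y vanishes on the null cone, it is a multiple of g, hence zero.

A nonempty open subset of the null cone spans T_pM. So if W_p ≠ 0, there is a basis of null vectors on which w is positive.

## 3. Curvature forces compactness

**Proposition 2.** *Suppose M has no tight line. Let f_k ∈ Conf(M), with p_k → p and f_k(p_k) → q. If W_p ≠ 0, then (f_k) has a convergent subsequence.*

*Proof.* Choose null coordinates at p such that each w(X_i) has a positive lower bound on U. Take δ small enough that θ_i^s(p) ∈ U₁ for all i and all |s| ≤ δ.

Let γ(s) = θ_i^s(x), for |s| ≤ δ, be any flow segment contained in U. Consider the equation

$$y''+ry=0,\qquad r=\frac{\mathrm{Ric}(\gamma',\gamma')}{n-2}.$$

Let y₀ and y₁ be its solutions with initial data (1,0) and (0,1). Shrinking δ, we may assume that |y₀(s)| ≤ 2 and |y₁(s)| ≥ |s|/2 on all such segments.

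**Step 1: two identities.** Let f ∈ Conf(M). Write f∘γ = η∘φ, where η is an affinely parametrized null geodesic, |η′(0)| = 1, φ(0) = 0 and φ′ > 0. Put z = (φ′)^{−1/2}.

Under a conformal change of metric, the null affine parameter changes so that φ′ is a constant multiple of Ω²∘γ. Thus

$$z\cdot(\Omega\circ\gamma)\ \text{ is constant},\qquad |df\,X_i(x)|=z(0)^{-2}. \tag{2}$$

For null v,

$$\mathrm{Ric}_{\Omega^2g}(v,v)=\mathrm{Ric}_g(v,v)+(n-2)\,\Omega\,\mathrm{Hess}(\Omega^{-1})(v,v).$$

Define r̂, ŷ₀, ŷ₁ along η as r, y₀, y₁ were defined along γ. The last formula says that (φ′)² r̂∘φ = r + z″/z. If ŷ″ + r̂ŷ = 0, then

$$\big(z\cdot\hat y\circ\varphi\big)''=\Big(\frac{z''}{z}-(\varphi')^2\,\hat r\circ\varphi\Big)\,z\cdot\hat y\circ\varphi=-r\,z\cdot\hat y\circ\varphi .$$

Comparing initial data gives

$$z(0)\,z(s)\,\hat y_1(\varphi(s))=y_1(s),\qquad z(s)\,\hat y_0(\varphi(s))=z(0)\,y_0(s)+z'(0)\,y_1(s). \tag{3}$$

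**Step 2: estimates on one half of the segment.** Suppose f(x) lies in a compact set K. From now on, positive constants c, C and compact sets K′, K″ may depend on K, but not on f or x.

The segment f∘γ is tight. By Lemma 1(ii), one of its halves has bounded length. By (G), this half lies in a compact set K′, and along it η′, the affine parameter and r̂ are bounded. Hence ŷ₀, ŷ₁ and w(η′) are bounded there too.

Let J be whichever of [δ/2,δ] and [−δ,−δ/2] belongs to this half. By (3),

$$z(0)z(s)\ge c,\qquad |z'(0)|\le C\big(z(0)+z(s)\big)\qquad(s\in J). \tag{4}$$

By (1), w(γ′) = Ω^ε z^{−4} w(η′∘φ). The left side has a positive lower bound, so

$$z(s)^4\le C\,\Omega(\gamma(s))^{\varepsilon}\qquad(s\in J\cup\{0\}). \tag{5}$$

**Step 3: a volume estimate when n = 3.** We claim that

$$\Omega(x)\le C\qquad\text{whenever }x\in U_1\text{ and }f(x)\in K. \tag{6}$$

For s ∈ J, equations (2), (4) and (5) give

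$$\Omega(x)=\Omega(\gamma(s))\frac{z(s)}{z(0)}\le C\,\Omega(\gamma(s))\,z(s)^2\le C\,\Omega(\gamma(s))^{3/2}.$$

So on a parameter interval of length δ/2 we have both f(γ(s)) ∈ K′ and Ω(γ(s)) ≥ cΩ(x)^{2/3}.

Apply this along X₁. Then apply it along X₂ from each point so obtained, and then along X₃, enlarging the compact set each time. By Fubini's theorem, for suitable c and K″ the closed set

$$Q=\{s\in[-\delta,\delta]^3:\ f(\Phi_x(s))\in K'',\ \ \Omega(\Phi_x(s))\ge c\,\Omega(x)^{8/27}\}$$

has measure at least (δ/2)³. Since f is injective,

$$\mathrm{vol}_g(K'')\ge\int_{\Phi_x(Q)}\Omega^3\,d\mathrm{vol}_g\ge c\,\Omega(x)^{8/9}.$$

This proves (6).

**Step 4: conclusion.** Take f = f_k and x = p_k with k large, and choose s ∈ J. Both x and γ(s) lie in U₁, and their images lie in a fixed compact set. By (5), together with (6) when n = 3, both z(0) and z(s) are bounded above. By (4), z(0) is then bounded away from zero and z′(0) is bounded.

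By (2), both df_k X_i and X_i log Ω_k = −z′(0)/z(0) are bounded at p_k. The X_i form a frame, so df_k(p_k) and d log Ω_k(p_k) are bounded.

In particular Ω_k(p_k) is bounded above. By (1), w has a positive lower bound on the bounded vectors df_k X₁(p_k). Hence W_q ≠ 0. We may therefore apply the argument above to f_k⁻¹ at the points f_k(p_k) → q. It shows that df_k(p_k)⁻¹ is bounded. Now apply (P). ∎

## 4. Nonproperness propagates

Given a sequence (f_k), let Λ be the set of points x with the following property: along some subsequence there are points x_k → x such that f_k(x_k) converges.

**Lemma 3.** *Suppose p_k → p and f_k(p_k) → q.*

*(i) If M has no tight ray, then (f_k) and (f_k⁻¹) are uniformly bounded on every compact set. In particular Λ = M.*

*(ii) If M has no tight line, the closure of Λ has nonempty interior.*

*Proof.* (i) Null coordinates show that every point has a relatively compact neighbourhood V in which any two points are joined by a chain of at most n tight segments. Suppose f_k(x_k) is bounded for some points x_k ∈ V. Then n applications of Lemma 1(i) show that the union of the sets f_k(V) is bounded. Since M is connected, this propagates from p to every point. The same argument applies to the inverses, starting from q.

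(ii) Take null coordinates at p. Let x ∈ Λ, and suppose that the segment θ_i^{[−δ,δ]}(x) lies in U. Apply Lemma 1(ii) to the images of the corresponding segments through the points x_k. Along a subsequence the same half always has bounded image. So one half of the segment through x lies in Λ. Taking limits, the closure $\overline\Lambda$ has the same property.

We show by induction on j that $\Phi_p(Q\times\{0\})\subset\overline\Lambda$ for some closed box Q ⊂ [−δ,δ]^j with nonempty interior. For j = 0 this says that $p\in\overline\Lambda$.

Given Q, let Q⁺ and Q⁻ be the sets of parameters in Q for which the forward, respectively backward, half of the X_{j+1}-segment lies in $\overline\Lambda$. These two closed sets cover Q, so one of them contains a box with nonempty interior. Its product with [0,δ] or [−δ,0] is the next box. The case j = n proves (ii). ∎

**Proof of Theorem B(i).** Take a sequence as in (∗). By Proposition 2, W vanishes on Λ, hence on its closure. Apply Lemma 3(ii). ∎

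**Lifting.** A sequence as in (∗) lifts to the universal cover M̃. We can choose the lifts so that they satisfy (∗); they are divergent by (P). Lift h, and call a geodesic in M̃ tight if its projection is tight. Then (T2) and Lemma 1 hold in M̃, and the lifted maps preserve tightness. So Lemma 3 also holds for the lifts.

## 5. The conformally flat case

Let Ein = S¹ × S^{n−1} be the space of null half-lines [X] in ℝ^{2,n}. Its universal cover is **E**.

In this section M is conformally flat, and (f_k) denotes the lift to M̃ of a sequence as in (∗). By Liouville's theorem there are a developing map D: M̃ → Ein and matrices A_k ∈ O(2,n) with

$$D\circ f_k=A_k\circ D.$$

We have ‖A_k‖ → ∞, since otherwise (P) would give a convergent subsequence of (f_k). Pass to a subsequence with A_k/‖A_k‖ → A ≠ 0.

Let A\* be the adjoint of A for the form of signature (2,n). Then A_k⁻¹/‖A_k‖ → A\*, and A\*A = AA\* = 0. So the images of A and A\* are totally isotropic, and they have the same dimension, which is 1 or 2. Put

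$$Z=\{[X]\in \mathrm{Ein}:AX=0\},\qquad Z'=\{[X]\in \mathrm{Ein}:A^*X=0\}.$$

Both sets are closed and nowhere dense. Off Z, the maps A_k converge locally smoothly to α([X]) = [AX]. Off Z′, their inverses converge locally smoothly to α′([X]) = [A\*X].

**Proposition 4.** *If (f_k) and (f_k⁻¹) are uniformly bounded on compact subsets of M̃, then D is a covering map. Hence M̃ is conformal to **E**.*

*Proof.* Give M̃ the Riemannian metric h_D = D\*(dt² + dσ²). It suffices to prove that h_D is complete.

Off D⁻¹(Z), the maps f_k are locally bounded and locally equi-Lipschitz. Pass to a subsequence that converges there to a continuous map F. Then D∘F = α∘D. Likewise we may assume that f_k⁻¹ → F′ off D⁻¹(Z′), with D∘F′ = α′∘D. We have

$$F^{-1}(K)\text{ and }F'^{-1}(K)\text{ are relatively compact in }\tilde M\text{ for every compact }K. \tag{7}$$

Indeed, if K₁ is a compact neighbourhood of K, then F⁻¹(K) lies in the bounded set ⋃_k f_k⁻¹(K₁). The argument for F′ is symmetric.

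*Claim. Suppose A has rank 2. Let Δ ⊂ Ein be the closed null geodesic defined by the plane Π = im A. Then each component of D⁻¹(Δ) covers Δ.*

We have ker A\* = Π^⊥. The only null vectors of Π^⊥ lie in Π, so Z′ = Δ.

Let y ∈ D⁻¹(Δ), and represent D(y) by X ∈ S¹ × S^{n−1}. The null geodesics from X with a given time orientation are

$$s\mapsto\cos s\,X+\sin s\,Y,$$

where Y ranges over an (n−2)-sphere in X^⊥. They are also geodesics of dt² + dσ². Exactly one point Y₀ of this sphere lies in Π. Let γ_Y: [0,b(Y)) → M̃ be the maximal lift starting at y.

Consider the set of pairs (Y,s) with Y ≠ Y₀ and 0 < s < min(π,b(Y)). It is connected, because a punctured sphere is connected (for n = 3 it is one point) and b has a positive lower bound. On this set F′(γ_Y(s)) is defined. Since A\*X = 0,

$$D\big(F'(\gamma_Y(s))\big)=[A^*Y].$$

The space A\*(X^⊥) has dimension one, so the right side takes at most two values. The fibres of D are discrete, so F′(γ_Y(s)) is constant.

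By (7), all these points γ_Y(s) lie in one compact set. Hence b(Y) > π for Y ≠ Y₀. By continuous dependence on initial data, γ_{Y₀}(s) lies in the same compact set for s < min(π,b(Y₀)). Hence b(Y₀) > π as well.

Thus Δ lifts for time π in both directions from every point of D⁻¹(Δ). This proves the claim.

Now fix x ∉ D⁻¹(Z), and let γ: [0,1) → M̃ be an h_D-geodesic starting at x. Its development extends to an analytic curve X: ℝ → S¹ × S^{n−1}. The analytic function AX(s) is nonzero at s = 0. So it is nonzero on some interval (s₀,1), and its direction α(D(γ(s))) has a limit as s increases to 1.

If A has rank 1, then F∘γ is constant on (s₀,1). If A has rank 2, then F∘γ lifts a convergent path in Δ, so it converges by the claim. In both cases (7) shows that γ(s) stays in a compact set as s → 1. So γ extends beyond 1.

The exponential map at x is therefore defined on the whole tangent space. By the Hopf–Rinow theorem, h_D is complete. ∎

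**Proposition 5.** *If M has no tight line, then M̃ contains two distinct null geodesic segments with the same endpoints.*

*Proof.* By Lemma 3(ii), there is x ∉ D⁻¹(Z) such that, along a subsequence, x_k → x and f_k(x_k) → y for suitable points x_k and y. Write D(x) = [X]. Then D(y) = [AX].

Choose a totally isotropic plane containing im A\*. It lies in (im A\*)^⊥ = ker A, and it contains a vector Y ≠ 0 orthogonal to X. The curve

$$\ell(s)=[X+sY],\qquad s\in\mathbb R,$$

is an open null arc of Ein along which t changes by π. The map α is constant on it, with value D(y).

Let V be a neighbourhood of y on which D is injective and (T2) holds. Fix R > 0. Choose a small connected neighbourhood O of ℓ([−R,R]) such that A_k(O) ⊂ D(V) for large k. Then

$$f_k^{-1}\circ(D|_V)^{-1}\circ A_k:\ O\to\tilde M$$

is a section of D. For large k it sends D(x_k) to x_k, and hence D(x) to x. So ℓ|[−R,R] lifts through x. The map f_k sends this lift into V, so the lift is tight.

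Since R is arbitrary, all of ℓ lifts to a tight null geodesic. There is no tight line, so this geodesic extends. The extension contains a compact segment along which t changes by exactly π.

The map D is injective on this segment, hence on a neighbourhood of it. The endpoints develop to antipodal points of Ein. All null geodesics from the first of these points reach the second at time π, and the nearby ones lift to the required segments. ∎

**Lemma 6.** *Let M be globally hyperbolic, with Conf(M) acting nonproperly. Suppose M̃ is conformal to an open subset of **E** in such a way that a Cauchy surface of M lifts to a Cauchy surface S of **E**. Then M is simply connected.*

*Proof.* The group Γ = π₁(M) acts freely and properly on the compact set S, so it is finite. By Liouville's theorem it extends to a group of time-orientation preserving conformal maps of **E**.

Its image in O(2,n) is conjugate into O(2) × O(n). After conjugation, its elements therefore have the form (t,x) ↦ (t+a,Rx) with R ∈ O(n). Finiteness forces a = 0.

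The surface S is a Γ-invariant graph over S^{n−1}, so Γ acts freely on S^{n−1}. If Γ ≠ 1, its space of fixed vectors in ℝ^{2,n} is therefore exactly the negative definite plane ℝ². The matrices A_k normalize the image of Γ, so they preserve this plane and lie in O(2) × O(n). This contradicts ‖A_k‖ → ∞. ∎

## 6. Proofs of the rigidity results

**Proof of Theorem A.** Suppose the action is nonproper, and take a sequence as in (∗). There are no tight lines, since a tight line contains a tight ray. By Lemma 3(i) and Proposition 2, W vanishes everywhere. Lemma 3(i) for the lifts and Proposition 4 show that M̃ is conformal to **E**.

If M is globally hyperbolic, its Cauchy surfaces lift to Cauchy surfaces of M̃. Lemma 6 then gives M = M̃. ∎

**Proof of Corollary 1.** The spacetime M is globally hyperbolic [GZ1]. An achronal future ray γ would satisfy γ(0) ∉ I⁻(γ), which the hypothesis excludes. Past rays are excluded in the same way.

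By Theorem A, either M is conformal to **E**, or Conf(M) acts properly and so preserves a metric in the conformal class. In the latter case the splitting L ⋉ N follows by applying [GZ1, Corollary 1.3] to that metric.

Conversely, Conf↑(**E**) is essential. The map ψ¹ in §7 is an explicit essential element. ∎

**Proof of Corollary 2.** (1) Apply Lemma 1(ii) with K = M, cutting segments at their midpoints. It shows that tight segments have bounded length, so there are no tight rays. Apply Theorem A. A group acting properly on a closed manifold is compact.

(2) We may assume that the fibres are connected. Let M̂ be the associated infinite cyclic cover. Let τ: M̂ → ℝ lift the fibration, and let T be the deck transformation with τ∘T = τ+1.

Lift h from M. On causal vectors we have |dτ(v)| ≥ c|v|. So τ is a temporal function that is unbounded at both ends of every inextendible causal curve. In particular M̂ is globally hyperbolic.

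Choose x₀ ∈ M̂ and m ≥ 1 with x₀ ≪ T^m x₀. In the finite cover M̂/⟨T^m⟩ of M, every point lies on a closed timelike curve. The open sets I⁺(x) ∩ I⁻(x) therefore partition this connected manifold, so each is the whole manifold. Hence for every y ∈ M̂ and all large j,

$$T^{-mj}x_0\ll y\ll T^{mj}x_0.$$

By compactness, one j works for all y ∈ τ⁻¹([0,m]). It follows that y ≪ y′ whenever τ(y′) − τ(y) ≥ (2j+1)m. So M̂ has no achronal ray. By Theorem A, either M̂ is conformal to **E** or Conf(M̂) acts properly.

Let G ⊂ Conf(M) be the subgroup preserving the cohomology class of the fibration up to sign. It is closed, contains the identity component, and equals Conf(M) if b₁(M) = 1. Each element of G has a lift to M̂ sending x₀ into τ⁻¹([0,1]). If Conf(M̂) acts properly, these lifts form a relatively compact set, so G is compact. ∎

**Proof of Theorem B(ii).** In the analytic case, part (i) shows that W vanishes everywhere. So M is conformally flat in either case. We use two known results.

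- A simply connected, globally hyperbolic, conformally flat spacetime embeds as a causally convex open subset of its maximal conformally flat extension, with Cauchy surfaces going to Cauchy surfaces ([Ro]; [Sm, Theorem 1]).
- A maximal globally hyperbolic conformally flat spacetime that contains two distinct homotopic null geodesics with the same endpoints is a finite quotient of **E** [Ro].

By Proposition 5, the maximal extension of M̃ is a finite quotient of **E**. It is simply connected, so it is **E**. Lemma 6 gives M = M̃. ∎

**Proof of Corollary 3.** By [GZ1, §2], M is globally hyperbolic and has no achronal future ray. Moreover, each I⁺(x) contains all sufficiently late level sets of a Cauchy temporal function.

Take a sequence as in (∗) in Conf↑(M). The proof of Lemma 1(i) applies to future-directed segments. So Λ contains every short future null segment that starts in Λ. Every point of I⁺(p) is reached from p by a chain of such segments, so I⁺(p) ⊂ Λ. The same holds for I⁺(q) and the inverse sequence, and both statements hold for every subsequence. By Proposition 2, W vanishes on I⁺(p) ∪ I⁺(q).

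Let M₁ be the union of all the sets I⁺(x) on which W vanishes. It is a connected open future set, invariant under Conf↑(M), and it contains a Cauchy surface of M. It is globally hyperbolic, conformally flat and has no achronal line.

Pick a ∈ I⁺(q). Along a subsequence, choose a_k → a with f_k⁻¹(a_k) → a′. Pick x ∈ I⁺(p) ∩ I⁺(a′). Along a further subsequence, choose x_k → x with f_k(x_k) → y. For large k we have a_k ≪ f_k(x_k), so y ∈ J⁺(a) ⊂ M₁.

The restrictions of the f_k to M₁ are divergent by (P). So Conf(M₁) acts nonproperly, and Theorem B(ii) applies to M₁. ∎

## 7. Essential spacetimes with horizons

We now prove Theorem C, with n = dim Σ + 1.

**Step 1: a flat model.** Represent (t,x) ∈ **E** by the null vector (cos t, sin t, x), and set

$$u=\sin t+x_1,\qquad v=\sin t-x_1,\qquad a=\cos t+x_2,\qquad b=\cos t-x_2.$$

In these linear coordinates the quadratic form is −uv − ab + x₃² + … + x_n². The linear flow

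$$(u,v,a,b)\mapsto(e^{2s}u,\ e^{-2s}v,\ e^{s}a,\ e^{-s}b),$$

which fixes x₃,…,x_n, induces a conformal flow ψ^s on **E**.

This flow fixes o = (0,e₂). The eigenvalues of dψ^s at o are e^s, e^{−3s} and e^{−s}, the last with multiplicity n−2. So ψ¹ has Jacobian e^{−n} at a fixed point, and it preserves no metric.

The flow also fixes the points (π/2 + jπ, ±e₁), j ∈ ℤ. These are all the lifts of the u- and v-axes. Put

$$M_0=\mathbf E\setminus\Big(J^+\big(\{(\tfrac\pi2,\pm e_1)\}\big)\cup J^-\big(\{(-\tfrac\pi2,\pm e_1)\}\big)\Big).$$

This open set is invariant and causally convex. It has {t = 0} as a Cauchy surface, and it contains no lift of the u- or v-axis.

Let O₀ = M₀ ∩ {uv ≠ 0}, which is dense, open and invariant. In Ein, the images under ψ^s of a compact subset of O₀ converge uniformly to the u-axis as s → +∞ and to the v-axis as s → −∞. Hence

$$\text{for compact }K\subset O_0,\quad\psi^s(K)\text{ leaves every compact subset of }M_0\text{ as }|s|\to\infty. \tag{8}$$

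**Step 2: changing the topology.** The generator of the flow has squared norm 4uv + ab, which equals −3 at (0,e₁). Choose a small closed disc B ⊂ {t = 0} ∩ O₀ around this point, on which the generator is timelike.

The orbits through B are timelike, so each meets {t = 0} once and transversally. By (8), they form a properly embedded tube ℝ × B. On this tube the metric g₀ of **E** has the form

$$g_0=\lambda^2\big(-(ds+\beta)^2+\mu\big).$$

Here λ is a positive function on the tube, β is a one-form on B, and μ is a Riemannian metric on B.

Let B′ = B # Σ. Choose a smooth map π: B′ → B that is the identity near the boundary. Choose a positive semidefinite symmetric tensor κ on B′ that vanishes near the boundary and makes π\*μ + κ positive definite.

Replace ℝ × B by ℝ × B′ to obtain a manifold M. The map id × π extends by the identity to a proper smooth map ϖ: M → M₀. The tensor

$$g=\varpi^*g_0+(\lambda\circ\varpi)^2\kappa$$

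is a Lorentzian metric. The flow extends to M by translation in s. It is conformal for g and commutes with ϖ.

We claim that *every Lorentzian metric g′ ≥ g on M has ϖ⁻¹({t = 0}) ≅ S^{n−1} # Σ ≅ Σ as a Cauchy surface.*

Indeed, g′ ≥ ϖ\*g₀, and g′ is positive definite on ker dϖ. So ϖ sends nonzero causal vectors to nonzero causal vectors. Thus t∘ϖ is a temporal function, and (M,g′) is strongly causal. An inextendible causal curve therefore leaves every compact set at both ends. Since ϖ is proper, its image is inextendible in M₀, so it meets {t = 0} exactly once. This proves the claim.

**Step 3: adding curvature.** Let f = ψ¹ and O = ϖ⁻¹(O₀). By (8), we can choose closed balls B₁, B₂, … in O such that:

- every nonempty open subset of M contains some B_j;
- for each j, the sets f^i(B_j), i ∈ ℤ, are disjoint and form a locally finite family in M.

Suppose f is conformal for a Lorentzian metric g′, and let ν be a small symmetric tensor supported in the interior of B_j. Define positive functions ρ_i by g′ = ρ_i (f^{−i})\*g′, and put

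$$g''=g'+\sum_{i\in\mathbb Z}\rho_i\,(f^{-i})^*\nu .$$

The sum is locally finite. On f^i(B_j) we have g″ = ρ_i (f^{−i})\*(g′+ν). So g″ is a smooth Lorentzian metric for which f is conformal. It tends to g′ smoothly on compact sets as ν → 0.

We can choose ν ≥ 0, arbitrarily small, such that W(g″) ≠ 0 at the centre of B_j. First take ν ≥ 0 and positive definite near the centre. Then, if necessary, make a much smaller change to its 2-jet there (its 3-jet if n = 3), supported where ν is positive definite.

Starting from g, do this successively for j = 1, 2, …. Nondegeneracy on a compact set and nonvanishing of W at finitely many points are open conditions. So if the perturbations decrease fast enough along a compact exhaustion, the metrics converge smoothly on compact sets to a Lorentzian metric g_∞ ≥ g with W ≠ 0 at the centre of every B_j.

No nonempty open subset of (M,g_∞) is conformally flat. By Step 2, it is globally hyperbolic with Cauchy surface Σ. The map f is conformal for g_∞ and has Jacobian e^{−n} at its fixed point o, so it is essential. ∎
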